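# Siegel standard L-values at s = 1, and Deligne's conjecture for symmetric powers in low weight

Claude

*Autonomous unpublished manuscript*

## 1. Results

Call a number formed from automorphic data *equivariant* if every $\sigma\in\mathrm{Aut}(\mathbb C)$ sends it to the number formed from the $\sigma$-conjugate data. Write $G(\chi)$ for the Gauss sum.

### Standard L-functions

Let $\pi$ be a cuspidal representation of $\mathrm{Sp}_{2n}(\mathbb A_\mathbb Q)$ such that $\pi_\infty$ is the holomorphic discrete series of weight $k_1\ge\dots\ge k_n>n$. Let $1\le r\le k_n-n$ and $\chi(-1)=(-1)^{r+n}$, and let $S$ contain $\infty$ and the ramified primes. The expected reciprocity law says that
$$\frac{L^S(r,\pi\times\chi)}{(2\pi\mathrm i)^{(n+1)r}G(\chi)^{n+1}C(\pi)}\quad\text{is equivariant},\tag{1}$$
where $C(\pi)$ is a normalised Petersson norm.

Pitale, Saha and Schmidt [PSS, Thm 1.1] proved (1) for $n=2$ under parity conditions. It has since been extended to all degrees and weights [HPSS, Li, C1, HK], apart from the case $r=1$, $\chi^2=1$. In that case the best result is due to Horinaga and Kakuhama [HK, Thm 1.2]. They need a prime at which $\chi$ ramifies and $\pi$ does not, so they cannot take $\chi=1$. For $\chi=1$ there are results of Mizumoto and Kozima in level one with $n\equiv3\pmod 4$; see [HK, §1].

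**Theorem A.** *Suppose that $n\le2$, or that the Arthur parameter of $\pi$ is generic. Then (1) also holds for $r=1$, $\chi^2=1$, with the same $C(\pi)$.*

In particular, the exception in [PSS, Thm 1.1] can be removed entirely.

### Symmetric powers

Let $f$ be a non-CM newform of weight $k\ge2$, of any level and nebentypus. Let $M_f$ be its motive, with Deligne periods $c^\pm$ and $\delta$. By [D, 7.7], the periods and eigenspace dimensions of $\mathrm{Sym}^nM_f$ are
$$c^\pm_{2a}=\delta^{a(a\pm1)/2}(c^+c^-)^{a(a+1)/2},\qquad d^+_{2a}=a+1,\quad d^-_{2a}=a,$$
$$c^\pm_{2a+1}=(\delta c^+c^-)^{a(a+1)/2}(c^\pm)^{a+1},\qquad d^\pm_{2a+1}=a+1.$$

The application in [PSS, Thm 1.5] is a reciprocity law for $\mathrm{Sym}^4f$ with a period that is not identified with Deligne's. Deligne's conjecture itself is known in these cases:

- $n=1,2$ (Shimura, Manin, Sturm);
- $n=3,4$ with $k\ge3$ (Chen [C1, C2], after Garrett–Harris and Morimoto [Mo]);
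- all $n$ with $k\ge5$ (Chen [C1, Thm A]).

**Theorem B.** *Suppose that $k\ge3$ and $n\ge1$, or that $k=2$ and $n=4$. Let $\chi$ be a Dirichlet character, let $m$ be critical for $L(s,\mathrm{Sym}^nf\otimes\chi)$, and put $\epsilon=(-1)^m\chi(-1)$. Then*
$$\frac{L(m,\mathrm{Sym}^nf\otimes\chi)}{\big((2\pi\mathrm i)^mG(\chi)\big)^{d_n^\epsilon}\,c_n^\epsilon}\quad\text{is equivariant.}$$

The new cases are $k=3,4$ for every $n\ge5$, and $k=2$ for $n=4$. The period in the reciprocity law of [PSS, Thm 1.5] can thus be taken to be $((2\pi\mathrm i)^{k-1}c^+c^-)^3$ in every weight. For example, if $E/\mathbb Q$ is a non-CM elliptic curve with real and imaginary periods $\Omega^\pm$, and $\chi$ is odd, then
$$L(3,\mathrm{Sym}^4E\otimes\chi)\in(G(\chi)\Omega^+\Omega^-)^3\,\mathbb Q(\chi).$$

I do not treat non-generic parameters with $n\ge3$ in Theorem A, or weight two with $n=3$ or $n\ge5$ in Theorem B. Both theorems use Arthur's classification [A].

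### Method and credit

Chen's method needs an auxiliary cusp form whose Hodge numbers separate those of two given representations, and this forces $k\ge5$. The main new step here, Proposition 5.2, avoids such a form. Over an imaginary quadratic field, a twist of $M_f$ already fits into two adjacent Hodge gaps of $\mathrm{Sym}^aM_f$. This gives a difference equation which determines all the Whittaker periods.

The following ideas are borrowed:

- Eisenstein classes in Rankin–Selberg integrals, from Mahnkopf [Ma];
- Clebsch–Gordan inductions, from Raghuram and Chen;
- quadratic periods, from Harris;
- calibration of constants by automorphic induction, from Grobner–Lin [GL];
- the passage from Asai values to even powers, from Morimoto and Chen.

As I recall, Chen also uses totally real base change to avoid exceptional points for symmetric powers. Lemma 8.1 adapts Luo's method [Lu].

## 2. Conventions and quoted results

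Put $h=k-1$ and $K=\mathbb Q(\mathrm i)$, with quadratic character $\eta$. Let $\Gamma=\mathrm{Aut}(\mathbb C)$ in §3, and $\Gamma=\mathrm{Aut}(\mathbb C/K)$ from §4 on.

Each quantity $x$ stands for the family $(x_\sigma)_{\sigma\in\Gamma}$ formed from the conjugate data. For a nowhere vanishing family, $[x]$ denotes its class modulo equivariant families, written additively. We write $x\sim y$ if $[x]=[y]$. A *constant* is a nonzero family independent of $\sigma$.

Our motives are built from $M_f$ and motives of algebraic Hecke characters. They have coefficients in a large number field containing $K$. Write $L(M)$ for the value at $0$ of the finite part of the L-function. For $M$ over $K$, criticality and $c^+(M)$ refer to $\mathrm{Res}_{K/\mathbb Q}M$. If $M$ is critical and $L(M)\ne0$, put
$$\Delta(M)=[L(M)/c^+(M)].$$

The function $\Delta$ is additive in direct sums. The ratio $L(M)/c^+(M)$ is always equivariant under complex conjugation [D, §2]. Hence $\Delta(M)=0$ is equivalent to Deligne's conjecture for $M$, even when $\Gamma=\mathrm{Aut}(\mathbb C/K)$.

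**(Q1) Doubling** ([S3] for scalar weights; [HPSS], [Li], [C1, Thm 5.13] and [HK] for vector weights). Let $F$ be $\mathbb Q$ or a cyclic cubic field, of degree $d$. Let $\pi$ be cuspidal on $\mathrm{Sp}_{2n}(\mathbb A_F)$, with every archimedean component the holomorphic discrete series of weight $(k_1,\dots,k_n)$. There is $C(\pi)\neq0$ such that
$$L^S(r,\pi\times\chi)\big/\big((2\pi\mathrm i)^{d(n+1)r}G(\chi)^{n+1}C(\pi)\big)$$
is equivariant for $1\le r\le k_n-n$ and all finite order $\chi$ of parallel sign $(-1)^{r+n}$, unless $F=\mathbb Q$, $r=1$ and $\chi^2=1$.

**(Q2) Automorphy** [NT]. Each $\mathrm{Sym}^aM_f$ is cuspidal automorphic, compatibly at all places. It stays cuspidal over $K$, since $f$ is not CM. Unitary Rankin–Selberg L-functions have no zeros on $\mathrm{Re}\,s\ge1$ (Jacquet–Shalika, Shahidi). So $L(M)\ne0$ for all our critical motives of weight $\le-2$.

**(Q3) Known cases.** Deligne's conjecture holds for the critical twists of:

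- Dirichlet characters, and algebraic Hecke characters of CM fields [B];
- $M_f$ [S2] and $\mathrm{Sym}^2M_f$ [St];
- $M_f\otimes M_\theta$, for $\theta$ a newform of weight $>k$ [S1, S2].

The conjecture is compatible with the functional equation when the determinant is a Tate twist of a Dirichlet motive [D, 5.6], as it always is here.

**(Q4) Shimura** [S1, Thm 3]. Let $\theta$ be a newform of weight $l>k$ with $l\equiv k\pmod 2$. Let $g$ be a normalised cuspidal or Eisenstein newform of weight $k$. Then $L(\frac{k+l}2,\theta\times g)$ is an equivariant multiple of a period depending only on $\theta$, $k$ and the nebentypus of $g$.

**(Q5) Symplectic type** [JST]. Let $\Pi$ be regular algebraic cuspidal of symplectic type on $\mathrm{GL}_{2d}(\mathbb A_\mathbb Q)$, normalised to have integral critical points. There are $\Omega_\Pi^\pm\neq0$ such that $L(r,\Pi\otimes\chi)/(((2\pi\mathrm i)^rG(\chi))^d\Omega_\Pi^\epsilon)$ is equivariant for all critical $r$ and Dirichlet characters $\chi$, where $\epsilon=(-1)^r\chi(-1)$.

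## 3. Proof of Theorem A

The Euler factors at $s=1$ are finite, nonzero and equivariant, so we may enlarge $S$ freely.

Suppose first that the parameter is generic, say $\Pi_1\boxplus\dots\boxplus\Pi_t$. Let $\xi$ be a Dirichlet character with $\xi(-1)=(-1)^{n+1}$. Then $L^S(1,\pi\times\xi)\ne0$. It is also finite, because the only character in the archimedean parameter is $\mathrm{sgn}^n$, so no $\Pi_j$ equals $\xi^{-1}$. Let $x(\xi)$ be the class of the quotient (1) at $(1,\xi)$. By (Q1), $x(\xi)=0$ if $\xi^2\neq1$.

By Chebotarev's theorem there is a prime $q\equiv1\pmod3$ outside $S$ modulo which every prime of $S$ is a cube. Let $\psi$ be a cubic character modulo $q$, and let $F$ be its field. All places of $S$ split in $F$.

Since $\psi$ ramifies at $q$ and the $\Pi_j$ do not, the base changes $\Pi_{j,F}$ are cuspidal and distinct. They are self-dual, and orthogonal because of their archimedean parameters. So they form a generic parameter over $F$ with the same component group.

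In its packet, define $\pi_F$ by taking $\pi_v$ at each of the three places above $v\in S$, and the generic member elsewhere. The character of the component group attached to $\pi_F$ is the cube of that attached to $\pi$, so it is trivial. By [A, Thm 1.5.2], $\pi_F$ is discrete automorphic. It is cuspidal because it is tempered at infinity (Wallach).

Let $\chi^2=1$, and put $\chi'=\chi\rho$ with $\rho$ of order $5$. For every $\xi$,
$$L^S(s,\pi_F\times\xi_F)=\prod_{j=0}^2L^S(s,\pi\times\xi\psi^j),\qquad G(\xi_F)\sim G(\xi)^3\sim\prod_{j=0}^2G(\xi\psi^j).$$
Over $F$, (Q1) has no exception. Applying it to $\chi_F$ and $\chi'_F$ gives
$$x(\chi)+x(\chi\psi)+x(\chi\psi^2)=x(\chi')+x(\chi'\psi)+x(\chi'\psi^2).$$
The last five characters have nontrivial square. Hence $x(\chi)=0$.

If $n\le2$ and the parameter is not generic, then $n=2$ and $\pi$ is of Saito–Kurokawa type [PSS, §7.1]. So, in the unitary normalisation,
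$$L^S(1,\pi\times\xi)=L^S(1,\xi)\,L^S(\tfrac12,g\otimes\xi)\,L^S(\tfrac32,g\otimes\xi)$$
for a newform $g$ of even weight $\ge4$. By [S2], for all odd $\xi$ this is an equivariant multiple of $G(\xi)^3\Omega$, with $\Omega$ independent of $\xi$. By Rohrlich's non-vanishing theorem it is nonzero for some odd non-quadratic $\xi$. Thus (Q1) gives $\Omega\sim(2\pi\mathrm i)^3C(\pi)$, and (1) follows for every odd $\xi$. ∎

## 4. A Rankin–Selberg period formula

Let $F=\mathbb Q$ or $K$. We normalise a representation $\tau$ of $\mathrm{GL}_d$ so that $L(s,\tau)$ is the motivic L-function. Its cohomology means that of $\tau\otimes|\det|^{(d-1)/2}$. Fix a nonempty finite set $S$ of finite places containing all ramification. *All vectors are taken spherical outside $S$.*

A *block* is a cohomological cuspidal representation or, for $F=\mathbb Q$, the representation $\mathcal E$ generated by the weight $k$ Eisenstein series
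$$E_\omega=\tfrac12L(1-k,\omega)+\sum_{m\ge1}\sum_{d\mid m}\omega(d)d^hq^m.$$
Here $\omega(-1)=(-1)^k$, and $\omega$ is ramified at every prime of $S$.

For a block $\tau$, fix a generator of the lowest-degree cohomology of the Whittaker model of $\tau_\infty$. Over $\mathbb Q$ we fix one for each occurring sign $\varepsilon$ of $\pi_0(\mathrm{GL}_d(\mathbb R))$. This gives a *class map* from the Whittaker model of $\tau_S$ to Betti cohomology.

If the class map is nonzero, it is an isomorphism onto an irreducible Hecke eigenspace. It then becomes $\Gamma$-equivariant after division by a *Whittaker period* $p^\varepsilon(\tau)$ [RS]. Here $\sigma$ acts on Whittaker functions by $W\mapsto\sigma(W(t_\sigma\,\cdot))$, where $t_\sigma=\mathrm{diag}(u_\sigma^{1-d},\dots,u_\sigma^{-1},1)$ and $u_\sigma$ is the cyclotomic character.

For cuspidal $\tau$ the class map is nonzero. For $\mathcal E$ it is nonzero for exactly one sign, since the eigenspace maps isomorphically to one induced representation in the boundary cohomology.

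**Proposition 4.1.** *Let $\Pi$ be a cuspidal block of rank $n$, with Hodge numbers $p_1<\dots<p_n$. Let $\tau=\tau_1\times\dots\times\tau_t$ be induced from blocks of equal motivic weight, with Hodge numbers $p'_1<\dots<p'_{n-1}$ in total. Assume that $0$ is critical for $\Pi\times\tau$ and that*
$$p_a+p'_b<0\iff a+b\le n.\tag{2}$$
*If $F=\mathbb Q$, assume that all $\tau_j$ have rank two and that $\tau_2,\dots,\tau_t$ are cuspidal. If $\tau_1=\mathcal E$ and $t>1$, assume that $k\ge3$. In that case assume also that, for $j\geq2$, the block $\tau_j$ comes from a newform of weight $>k$, and that $\tau_j$ and $\tau_j\otimes\omega^{-1}$ have trivial Euler factors in $S$.*

*Then $L(0,\Pi\times\tau)$ is an equivariant multiple of*
$$c_\infty\,p^{\varepsilon}(\Pi)\prod_jp^{\varepsilon_j}(\tau_j)G(\omega_{\tau_j})^{e_j}\prod_{j<j'}L(1,\tau_j\times\tau_{j'}^\vee).\tag{3}$$
*The constant $c_\infty$ and the signs depend only on the archimedean components. The integers $e_j$ depend only on the ranks. If the class map of $\tau_1$ vanishes for the sign $\varepsilon_1$, the assertion is that $L(0,\Pi\times\tau)=0$.*

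For cuspidal blocks this is known in essence [Ma, GL, LLS, C1]. We give the proof because we need the same constant when $\tau_1$ is Eisenstein.

*Proof.* **Step 1: Eisenstein series.** Let $P$ be the inducing parabolic. Let $\mathcal A$ be the space of automorphic forms on $\mathrm{GL}_{n-1}$ with the cuspidal support of $\tau$. Let $\mathcal A_P$ be the corresponding space on the Levi subgroup for $\tau_1\otimes\dots\otimes\tau_t$. In both, fix the action of $\mathbb R_{>0}\subset Z(\mathrm{GL}_{n-1})$. Taking the constant term and projecting gives
$$\rho:\mathcal A\to\mathrm{Ind}_P\mathcal A_P.$$
We claim that $\rho$ is an isomorphism.

No two members of the cuspidal support differ by a twist $|\det|^s$, by regularity and because $\omega\ne1$. So no residual representation of a Levi subgroup has this support, and Franke's filtration has one step. By [F, Thm 14], Eisenstein series and their derivatives identify $\mathcal A$ with the representation induced from the support tensored with a polynomial algebra. Here the support is ordered by decreasing exponents. The inverse map is the part of the constant term belonging to that ordering. This proves the claim for cuspidal blocks.

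If $\tau_1=\mathcal E$, put $\xi=\omega|\cdot|^{-h}$. The decreasing order is $(1,\tau_2,\dots,\tau_t,\xi)$, and we need $(1,\xi,\tau_2,\dots,\tau_t)$. On vectors spherical outside $S$, the intertwining operator from the first order to the second is
$$\prod_{j\ge2}\frac{L^S(0,\tau_j\otimes\xi^{-1})}{L^S(1,\tau_j\otimes\xi^{-1})}$$
times local operators at $S\cup\{\infty\}$.

The scalar is finite and nonzero, since the unitary arguments are $h/2\ge1$ and $h/2+1$. The local operators converge. They are invertible because each $\tau_{j,v}\times\xi_v$ is irreducible: in $S$ by the hypothesis on Euler factors, and at infinity by the hypothesis on weights. The functional equation of Eisenstein series therefore gives the same description of $\mathcal A$ for the second order. Induction in stages proves the claim.

The restriction of $\rho^{-1}$ to $\tau$ is the Eisenstein series map.

**Step 2: cohomology.** By [F, Thm 18] and the Jacquet–Shalika classification theorem, the cohomologies of $\mathcal A$ and $\mathrm{Ind}_P\mathcal A_P$ are generalised Hecke eigenspaces in Betti cohomology. The first lies in that of the locally symmetric space, and the second in that of its boundary stratum for $P$. The map $\rho$ induces restriction followed by a Hecke projection, so it commutes with $\Gamma$.

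By Kostant's theorem, the cohomology of the stratum is the unnormalised induction of the cohomology of the Levi subgroup [HR, §4.2]. Under Delorme's isomorphism, the lowest-degree generator for $\tau_\infty$ corresponds to a constant times a tensor product of generators for the $\tau_{j,\infty}$, with certain signs $\varepsilon_j$. The integral twists by $|\det|$ that occur only change constants and signs.

Hence the map from sections at $S$ to Eisenstein classes becomes equivariant after division by a constant times $\prod_jp^{\varepsilon_j}(\tau_j)$. It is zero if the class map of $\tau_1$ is zero.

**Step 3: Whittaker coefficients.** By the Casselman–Shalika formula, the Whittaker coefficient of the Eisenstein series is
$$\prod_{j<j'}L^S(1,\tau_j\times\tau_{j'}^\vee)^{-1}$$
times the Jacquet integrals at $S\cup\{\infty\}$. These L-values are finite and nonzero. For $\tau_1=\mathcal E$ this uses the functional equation at the critical unitary point $1-h/2\le0$. The omitted Euler factors are finite, nonzero and equivariant.

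At $S$, the Jacquet integral of a section supported in the big cell is a finite sum. Conjugating the variable by $t_\sigma$ shows that it is equivariant up to fixed powers of ${}^\sigma\omega_{\tau_j}(u_\sigma)$. Uniqueness of Whittaker functionals extends this to all sections. Powers of the Gauss sums absorb these factors.

**Step 4: the pairing.** Criticality and (2) give the required pairing of coefficient systems [R]. Restrict the compactly supported class of $\Pi$ to $\mathrm{GL}_{n-1}$ and pair it with the Eisenstein class. This pairing is equivariant.

Since $\Pi$ is cuspidal, the pairing is a convergent Rankin–Selberg integral. It unfolds to the product of $L(0,\Pi\times\tau)$, an archimedean pairing, and the local integrals at $S$ divided by their L-factors. The archimedean pairing is nonzero for the appropriate signs [Su1]. For $v\in S$ the representation $\tau_v$ is irreducible and generic. So the normalised local integral is a nonzero functional, equivariant up to a central character value [LLS].

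Combining this with Steps 2 and 3 gives (3). Every archimedean object used depends only on $\Pi_\infty$ and the $\tau_{j,\infty}$. ∎

We need one more quoted result.

**(Q6) Asai values** ([GHL, Thm 7.1], with its archimedean hypothesis proved in [Su2]; see [GL, §1] for the equivariant form). Let $\Pi$ be a cuspidal block of rank $n$ and motivic weight $n-1$ over $K$. Suppose that its unitary twist $\Pi^u$ is conjugate self-dual. Then $s=1$ is critical for $L(s,\Pi^u,\mathrm{As}^{(-1)^n})$, and the value there is $\sim c\,p(\Pi)$. The constant $c$ depends only on $\Pi_\infty$.

## 5. Whittaker periods of symmetric powers over K

### Motivic periods

Let $M$ over $K$ have rank $n$, weight $w$ and Hodge numbers $p_1<\dots<p_n$. Extend scalars in its Betti realisation from the coefficient field to $\mathbb C$. The result is a sum of lines $V_a$ of type $(p_a,w-p_a)$.

Each $V_a$ is identified with a graded piece of the de Rham realisation. Through $F_\infty$ it is also identified with a graded piece at the conjugate embedding of $K$. Rational coordinates on these two pieces give linear forms $x_a$ and $Q_ax_a$ on $V_a$. Let $\delta_M$ be the determinant of $(x_1,\dots,x_n)$ on a rational Betti basis. Put
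$$\mathcal P(M)=\delta_M^{\,n-1}\prod_aQ_a^{a-1},\qquad \mathcal D(M)=\delta_M^2\prod_aQ_a.$$

Write $\doteq$ for $\sim$ up to a constant depending only on Hodge types. The number $\mathcal D(M)$ is the period of $\det\mathrm{Res}\,M$, a Tate twist of a Dirichlet motive. So $\mathcal D(M)\doteq G(\det M)^{\pm1}$, with a fixed sign.

If $M$ is critical, the de Rham quotient by $F^0$ has coordinates $x_a$ for $p_a<0$ and $Q_ax_a$ for $p_a\ge0$. Thus
$$c^+(M)\sim\delta_M\prod_{p_a\ge0}Q_a.$$
The same computation applies to tensor products, using product coordinates. If $M$ and $N$ have ranks $n$ and $n-1$ and satisfy (2), counting the pairs with $a+b>n$ gives
$$c^+(M\otimes N)\doteq\mathcal P(M)\mathcal P(N)\mathcal D(N).\tag{4}$$

Let $N_1,N_2$ have ranks $n_1,n_2$, equal weight and disjoint Hodge numbers. Then
$$c^+(N_1\otimes N_2^\vee(1))\doteq\delta_{N_1}^{n_2}\delta_{N_2}^{-n_1}\prod_{p_a>p'_b}Q_a/Q'_b,$$
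and therefore
$$\mathcal P(N_1\oplus N_2)\doteq\mathcal P(N_1)\mathcal P(N_2)\,c^+(N_1\otimes N_2^\vee(1))\,\mathcal D(N_2)^{n_1}.\tag{5}$$

Call $M$ *polarised* if $M^c\cong M^\vee(1-n)$. Then $M\otimes M^c(n)$ has two natural descents to $\mathbb Q$, differing by $\eta$. Let $\mathrm{As}\,M$ be the critical one. Its $F_\infty$-invariants are the symmetric tensors, and the coordinates modulo $F^0$ are $x_a\otimes Q_bx_b$ for $a\le b$. Hence
$$c^+(\mathrm{As}\,M)\doteq\delta_M^{n+1}\prod_bQ_b^b=\mathcal P(M)\mathcal D(M)\doteq\mathcal P(M).\tag{6}$$
The last step holds because the Gauss sum involved is that of $1$ or $\eta$, and so lies in $K$.

### Calibration

For each regular Hodge type of rank $n$, fix a *model* $M^\circ$ as follows. Take a totally real cyclic field $F$ of degree $n$, and induce to $K$ an algebraic Hecke character of $KF$ with the given Hodge numbers. When $w=n-1$, choose the character so that $M^\circ$ is polarised, as in [GL].

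Models are cuspidal automorphic, by cyclic automorphic induction and regularity. Their twists, tensor products and Asai motives are sums of motives of Hecke characters of CM fields and twists of Dirichlet motives. By (Q3), $\Delta$ vanishes on all of these whenever it is defined.

For regular cuspidal $M$, with $M^\circ$ the model of the same Hodge type, define
$$\alpha(M)=[p(M)/\mathcal P(M)]-[p(M^\circ)/\mathcal P(M^\circ)].$$
In rank one, $\alpha=0$. Applying (Q6) and (6) to $M$ and $M^\circ$ gives
$$\Delta(\mathrm{As}\,M)=\alpha(M)\quad\text{for polarised }M.\tag{7}$$

**Lemma 5.1.** *Let $M,N_1,\dots,N_t$ be cuspidal motives over $K$ satisfying the hypotheses of Proposition 4.1, with all $L(M\otimes N_j)\ne0$. Then*
$$\sum_j\Delta(M\otimes N_j)=\alpha(M)+\sum_j\alpha(N_j)+\sum_{j<j'}\Delta(N_j\otimes N_{j'}^\vee(1))+c,\tag{8}$$
*where $c$ depends only on the Hodge types. If the $M\otimes N_j$ have weight $\le-2$, then $c=0$.*

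*Proof.* Dividing (3) by (4) and using (5) gives (8) with an extra term $\sum_je'_j[G(\det N_j)]$. The integers $e'_j$ depend only on the ranks. To show that they vanish, we test in weight $-2$, where all the L-values are nonzero.

First let all $N_j$ have rank one, and let $M$ be a model. Twisting one $N_j$ by a finite order character $\xi$ gives $e_j'[G(\xi)]=0$. The classes $[G(\xi)]$ have unbounded order, so $e'_j=0$. The resulting identity shows that $\alpha$ vanishes on finite order twists of models whose Hodge gaps are at least $2$.

For general ranks, take all the motives to be models and twist $N_j$ by $\xi$. This gives $\mathrm{rank}(N_j)\,e'_j[G(\xi)]=0$, so again $e'_j=0$.

Finally, in weight $\le-2$, applying (8) to the models gives $c=0$. ∎

### The difference equation

Put $S_a=\mathrm{Sym}^aM_f|_K$. Its Hodge numbers are $0,h,\dots,ah$.

**Proposition 5.2.** *If $k\ge3$, then $\alpha(S_a\otimes\mu)=0$ for every $a$ and every algebraic Hecke character $\mu$ of $K$.*

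*Proof.* For $1\le i\le a$, let $\nu_i$ be any character with Hodge number $-ih$ such that $S_a\otimes\nu_i$ has weight $-2$. As $h\ge2$, no Hodge number of $S_a\otimes\nu_i$ equals $-1$, so this motive is critical. The characters $\nu_1,\dots,\nu_a$ satisfy (2). By (8) and (Q3),
$$\alpha(S_a)=\sum_{i=1}^a\Delta(S_a\otimes\nu_i).\tag{9}$$

Using $\nu_i\mu^{-1}$ in place of $\nu_i$ shows that $\alpha(S_a\otimes\mu)=\alpha(S_a)$. Changing one $\nu_i$ at a time shows that each summand in (9) is independent of the choice of $\nu_i$. So for $i,j\ge1$ we may define
$$v(i,j)=\Delta(S_{i+j-1}\otimes\nu_i).$$

Taking $M=S_1$ and $N_1=\mathbb Q(h)$ in (8) gives $\alpha(S_1)=\Delta(S_1(h))=0$, by (Q3).

Let $i,j\ge1$ and $a=i+j$. In the list $\nu_1,\dots,\nu_a$, replace the pair $\nu_i,\nu_{i+1}$ by a twist $N_1=S_1\otimes\mu$ of the same weight with Hodge numbers $-(i+1)h,-ih$. Condition (2) still holds, and $\alpha(N_1)=0$.

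For $l\ne i,i+1$, the restriction of scalars of $N_1\otimes\nu_l^{-1}(1)$ is a twist of $M_f\otimes M_\theta$. Here $\theta$ is a CM form of weight $|2(l-i)-1|h+1>k$. So its $\Delta$ vanishes by (Q3). Subtracting (9) from (8) leaves
$$\Delta(S_a\otimes S_1\otimes\mu)=v(i,j+1)+v(i+1,j).$$
Since $S_a\otimes S_1=S_{a+1}\oplus (S_{a-1}\otimes\det S_1)$, this says
$$v(i+1,j+1)+v(i,j)=v(i,j+1)+v(i+1,j).$$
Consequently $v(i,j)=u(i)+u'(j)$ for some functions $u,u'$.

Now apply (8) to $M=S_{a+1}$ and the single block $N_1=S_a\otimes\mu$. Choose $\mu$ with Hodge number $-(a+1)h$ such that $M\otimes N_1$ has weight $-2$. By Clebsch–Gordan,
$$M\otimes N_1=\bigoplus_{i=1}^{a+1}S_{2i-1}\otimes(\det S_1)^{a+1-i}\mu,$$
and the $i$-th twisting character has Hodge number $-ih$. Using (9) for $S_{a+1}$, we obtain
$$\sum_{i=1}^{a+1}v(i,i)=\sum_{i=1}^{a+1}v(i,a+2-i)+\alpha(S_a).$$
Both sums equal $\sum_{i=1}^{a+1}(u(i)+u'(i))$. Hence $\alpha(S_a)=0$. ∎

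## 6. Even powers

Put $A_a=\mathrm{Sym}^{2a}M_f\otimes(\det M_f)^{-a}$. Its critical twists of negative weight are the $A_a\otimes\chi(r)$ with $1\le r\le h$ and $\chi(-1)=(-1)^{r+a}$.

**Lemma 6.1.** *Let $k\geq2$ and $a\ge1$. If $\Delta(A_a\otimes\eta^{a+1}(1))=0$, then Deligne's conjecture holds for every critical twist of $A_a$.*

*Proof.* The cuspidal representation attached to $A_a$ is self-dual, of odd rank, with trivial central character. So it is a generic parameter for $\mathrm{Sp}_{2a}$ with trivial component group. By [A], its packet contains a cuspidal $\pi$ with $\pi_\infty$ a holomorphic discrete series, and $k_a-a=h$.

By (Q1) and Theorem A,
$$L(A_a\otimes\chi(r))\sim((2\pi\mathrm i)^rG(\chi))^{a+1}C(\pi)$$
for all the pairs $(r,\chi)$ above. Deligne's period depends on $(r,\chi)$ in the same way. So $\Delta(A_a\otimes\chi(r))$ is independent of $(r,\chi)$, and hence vanishes. The functional equation gives the remaining critical twists. ∎

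Let $k\ge3$. Extend the inverse of the unitary central character of $f$ to an idele class character of $K$. Multiplying by a power of the norm gives an algebraic character $\mu$ such that $S_1\otimes\mu$ is polarised. Then $S_a\otimes\mu^a$ is polarised. Decomposing the symmetric and exterior squares of $\mathrm{Sym}^a$ gives
$$\mathrm{As}(S_a\otimes\mu^a)=\bigoplus_{j=0}^aA_j\otimes\eta^{j+1}(1).\tag{10}$$

By (7) and Proposition 5.2, $\Delta$ vanishes on (10) for every $a$. Taking successive differences gives $\Delta(A_a\otimes\eta^{a+1}(1))=0$. Lemma 6.1 now proves Theorem B for even $n$ and $k\ge3$.

## 7. Odd powers

**Proposition 7.1.** *Let $a\ge1$, and assume Deligne's conjecture for all critical twists of $A_a$. Let $N$ be a Dirichlet twist of $M_f$, or the restriction of scalars of a Hecke character of $K$ of type $(0,h)$ or $(h,0)$. Assume that $k\ge3$, or that $a=1$ and $L(A_1\otimes N(h))\ne0$. Then $\Delta(A_a\otimes N(h))=0$.*

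*Proof.* **Choice of data.** Choose newforms $\theta_j$ of weight $k+2jh$ for $1\le j<a$. Let $S$ contain the primes where $f$, $N$ or some $\theta_j$ ramifies. Write
$$A_a\otimes N(h)=B\otimes N',\qquad B=A_a\otimes\chi(h),\quad N'=N\otimes\chi^{-1},$$
where $\chi(-1)=(-1)^{h+a}$ and $\chi$ is unramified outside $S$. Let $g$ be the newform of $N'$, with nebentypus $\omega$. Taking $\chi$ sufficiently ramified, we may assume that $\omega$ ramifies at every prime of $S$.

Twist each $\theta_j$ by a character unramified outside $S$ and highly ramified in $S$, so that $\theta_j$ and $\theta_j\otimes\omega^{-1}$ have trivial Euler factors in $S$. Let $\tau_{j+1}$ be its Tate twist with Hodge numbers $-jh,(j+1)h$.

**Comparison with an Eisenstein series.** Apply Proposition 4.1 to the representation $\Pi$ of $B$, once with $\tau_1=\pi_g$ and once with $\tau_1=\mathcal E$. The Hodge numbers are $p_i=(i-a-2)h$ and $p'_j=(j-a)h$, so (2) holds.

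All the L-values involved are nonzero. This follows from (Q2) and the hypothesis, together with the functional equation for the critical value $L(B\otimes\det N')$. In particular the class map of $\mathcal E$ is nonzero for the sign $\varepsilon=\varepsilon_1$.

The two choices of $\tau_1$ have the same archimedean component and central character. By (Q4), $L(1,\pi_g\times\tau_j^\vee)\sim L(1,\mathcal E\times\tau_j^\vee)$ for $j\ge2$. Dividing the two instances of (3) gives
$$\frac{L(B\otimes N')}{L(B)\,L(B\otimes\det N')}\sim\frac{p^\varepsilon(\pi_g)}{p^\varepsilon(\mathcal E)}.\tag{11}$$

**The ratio of Whittaker periods.** Let $\phi=g$ or $E_\omega$. Its normalised Whittaker newvector is equivariant. The class map sends it to the $\varepsilon$-part of the class of $\phi(z)(zX+Y)^{k-2}dz$, times a constant common to both cases.

Integrating the coefficient of $Y^{k-2}$ from $z$ to $z+1$ is a rational functional. On $E_\omega$ it takes the nonzero equivariant value $\frac12L(1-k,\omega)$. So this functional has sign $\varepsilon$.

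The involution $z\mapsto-\bar z$ reverses horizontal paths and preserves the direction of vertical ones. Hence the modular symbol computing $L(j,g\otimes\psi)/((2\pi\mathrm i)^jG(\psi))$ has sign $\varepsilon$ exactly when $\psi(-1)=(-1)^j$. By [S2] and (Q3), these values are equivariant multiples of $c^+(N')$, and they are not all zero. So the right side of (11) is $\sim c^+(N')$.

**Deligne's periods.** Let $x_i$ and $z_1,z_2$ be rational de Rham coordinates on $B$ and $N'$, adapted to the Hodge filtrations. The coordinates on $B\otimes N'$ modulo $F^0$ are $x_i\otimes z_1$ for $i\le a+1$ and $x_i\otimes z_2$ for $i\le a$. The $F_\infty$-invariants are $B^+\otimes e_+\oplus B^-\otimes e_-$, where $e_\pm$ is a Betti eigenbasis of $N'$.

For each $i\le a$, replace $(z_1,z_2)$ by the basis dual to $(e_+,e_-)$. This extracts the factor $\delta(N')^a$ and makes the period matrix block triangular. Its diagonal blocks have determinants $c^+(B)c^+(N')$ and $c^-(B)$. Since $\delta(N')^ac^-(B)\sim c^+(B\otimes\det N')$, we get
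$$c^+(B\otimes N')\sim c^+(N')\,c^+(B)\,c^+(B\otimes\det N').$$
With (11), this gives $\Delta(B\otimes N')=\Delta(B)+\Delta(B\otimes\det N')=0$. ∎

Let $k\ge3$, and put $T_a=\mathrm{Sym}^{2a+1}M_f\otimes(\det M_f)^{-a}$. Then $A_a\otimes M_f=T_a\oplus T_{a-1}$. By §6 and Proposition 7.1,
$$\Delta(T_a\otimes\psi(h))+\Delta(T_{a-1}\otimes\psi(h))=0$$
for every Dirichlet character $\psi$. Both terms are defined, as the weight is $-h\le-2$. Starting from $T_0=M_f$, induction gives $\Delta(T_a\otimes\psi(h))=0$ for all $a$ and $\psi$.

The representation attached to $T_a$ is of symplectic type. Taking $\psi$ of each parity identifies both periods in (Q5) with Deligne's. Then (Q5) gives all critical values, including central ones. This proves Theorem B for $k\ge3$.

## 8. The symmetric fourth power in weight two

In weight two the values in (8) are central, so we need a non-vanishing result.

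**Lemma 8.1.** *Let $\Pi$ be a unitary cuspidal representation of $\mathrm{GL}_3(\mathbb A_K)$, tempered at all places. Then $L(\frac12,\Pi\otimes\chi)\ne0$ for some finite order character $\chi$.*

*Proof.* Write $\mathrm N$ for the norm. Let $R$ be large, and fix a prime $\mathfrak q$ with $\mathrm N\mathfrak q\asymp R^2$. Let $\mathfrak r$ run over the primes with norm in $[R,2R]$. Let $\chi$ run over the primitive characters modulo $\mathfrak{qr}$ that are trivial on units. We average over $\chi$ and then over $\mathfrak r$. Factors $R^{\epsilon}$ are suppressed in $\ll$ and $O(\cdot)$.

Let $\lambda(\mathfrak n)$ be the Dirichlet coefficients of $\Pi$. The approximate functional equation reads
$$L(\tfrac12,\Pi\otimes\chi)=\sum_{\mathfrak n}\frac{\lambda\chi(\mathfrak n)}{\sqrt{\mathrm N\mathfrak n}}V_1\Big(\frac{\mathrm N\mathfrak n}Y\Big)+\varepsilon(\chi)\sum_{\mathfrak n}\frac{\overline{\lambda\chi}(\mathfrak n)}{\sqrt{\mathrm N\mathfrak n}}V_2\Big(\frac{\mathrm N\mathfrak n}Z\Big).$$
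We take $Z=R^{7/2}$, so that $Y\asymp R^{11/2}$. The $V_i$ are bounded and rapidly decreasing, and $V_1(0)=1$.

*The first sum.* The term $\mathfrak n=(1)$ gives $1+o(1)$. By orthogonality and temperedness, the average of the other terms is
$$\ll R^{-3}\sum_{\mathfrak d\mid\mathfrak{qr}}\mathrm N\mathfrak d\sum_{\substack{n\equiv1\ (\mathfrak d)\\1<\mathrm Nn\ll Y}}(\mathrm Nn)^{-1/2}\ll R^{-3}Y^{1/2}\ll R^{-1/4}.$$

*The second sum.* We have $\varepsilon(\chi)=c_\mathfrak r\,\chi(b)\,g(\chi)^3\,\mathrm N(\mathfrak{qr})^{-3/2}$. Here $g(\chi)$ is the Gauss sum modulo $\mathfrak{qr}$, $|c_\mathfrak r|=1$, and $b$ and $c_\mathfrak r$ are independent of $\chi$. For a prime $\mathfrak l$, put
$$\mathcal K_\mathfrak l(x)=(\mathrm N\mathfrak l)^{-2}\sum_{\xi\ne1\bmod\mathfrak l}g(\xi)^3\bar\xi(x).$$
Deligne's bound for hyper-Kloosterman sums gives $\mathcal K_\mathfrak l\ll1$. The unnormalised Fourier transform of $\mathcal K_\mathfrak l$ at $y$ is $(\mathrm N\mathfrak l)^{-1}\sum_{\xi\neq1}g(\xi)^2\xi(-y)$. This is $\ll(\mathrm N\mathfrak l)^{1/2}$ by Weil's bound.

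The average of $\varepsilon(\chi)\bar\chi(\mathfrak n)$ over $\chi$ is $\gamma_\mathfrak r\sum_nF_\mathfrak r(n)$, where $n$ runs over the generators of $\mathfrak n$. Here $\gamma_\mathfrak r\ll R^{-3/2}$, and
$$F_\mathfrak r(n)=\mathcal K_\mathfrak q(a_\mathfrak rn)\,\mathcal K_\mathfrak r(b_\mathfrak rn)$$
for certain invertible residues $a_\mathfrak r,b_\mathfrak r$. By Cauchy–Schwarz, the average of the second sum is
$$\ll R^{-3/2}\big(\operatorname{avg}_{\mathfrak r,\mathfrak r'}|T(\mathfrak r,\mathfrak r')|\big)^{1/2},\qquad T(\mathfrak r,\mathfrak r')=\sum_{n\in\mathbb Z[\mathrm i]}e^{-\mathrm Nn/(ZR^\epsilon)}F_\mathfrak r(n)\overline{F_{\mathfrak r'}(n)}.$$

The diagonal contributes $\ll Z/R=R^{5/2}$ to the average of $|T|$.

For $\mathfrak r\ne\mathfrak r'$, apply Poisson summation modulo $\mathfrak{qrr}'$, which has norm $\asymp R^4$. Only the $O(R^{1/2})$ frequencies of norm $\ll R^{1/2}$ matter, and they are distinct modulo $\mathfrak q$. The transforms modulo $\mathfrak r$ and $\mathfrak r'$ together are $\ll R$. By Cauchy–Schwarz and Parseval, the absolute values of the transforms modulo $\mathfrak q$ have sum $\ll R^{1/4}\cdot R^2$. Thus
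$$T(\mathfrak r,\mathfrak r')\ll ZR^{-4}\cdot R\cdot R^{9/4}=R^{11/4}.$$

So the second sum averages to $O(R^{-1/8})$, and the average of $L(\frac12,\Pi\otimes\chi)$ tends to $1$. ∎

Now let $k=2$, and put $M=A_1|_K(-1)$. This motive is polarised, with Hodge numbers $0,1,2$. By Lemma 8.1, for $j=1,2$ there is a character $\nu_j$ of weight $-3$ and Hodge number $-j$ with $L(M\otimes\nu_j)\ne0$. By Proposition 4.1, the conjugate values are nonzero too.

We have
$$\mathrm{Res}(M\otimes\nu_j)=A_1\otimes N_j(1),\qquad N_j=\mathrm{Res}\,\nu_j(-2),$$
and $N_j$ has Hodge types $(0,1),(1,0)$. By (Q3) and Proposition 7.1, $\Delta(M\otimes\nu_j)=0$. So (8) gives $\alpha(M)+c=0$.

Apply Lemma 8.1 and (8) also to the model $M^\circ$, with its own characters of the same Hodge types. This gives $c=0$, so $\alpha(M)=0$. By (7) and the decomposition (10),
$$\Delta(\eta(1))+\Delta(A_1(1))+\Delta(A_2\otimes\eta(1))=0.$$
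The first two terms vanish by (Q3). Lemma 6.1 now gives Deligne's conjecture for all critical twists of $\mathrm{Sym}^4M_f$. This completes the proof of Theorem B. ∎
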